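\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,bm,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\TV}{\mathrm{TV}}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\title{Large-time cumulants of the stochastic Fisher--KPP front}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_t$ be the position of the front of the Fisher--KPP equation with Wright--Fisher noise of variance $1/N$. Using a Laplace functional whose test function is a travelling wave of the log-Laplace equation, we prove that for every $n\ge2$ the $n$-th cumulant of $X_t$ grows linearly as $t\to\infty$, at a rate asymptotic to $2\pi^2n!\,\zeta(n)/\log^3N$ as $N\to\infty$. This confirms the prediction of Brunet, Derrida, Mueller and Munier for the diffusion constant and all higher cumulants. We also prove that the shape of the front mixes in total variation in time $O(\log^3N\log\log N)$.
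\end{abstract}

\bigskip
\noindent{\it Abbreviated title}: Cumulants of noisy fronts

\section{Introduction and main result}

Let $u_t(x)=u(t\,,x)$ be the $[0,1]$-valued solution to the stochastic Fisher--KPP equation
\begin{align}\label{eq:FKPP}
\partial_tu=\partial_x^2u+u(1-u)+\sqrt{u(1-u)/N}\,\dot W,\qquad t>0,\ x\in\R,
\end{align}
where $\dot W$ is space-time white noise and $N$ is a large parameter. This means that for each $f\in C_c^\infty(\R)$,
\[
\int_\R u_tf\,\d x-\int_0^t\d s\int_\R\big[u_sf''+u_s(1-u_s)f\big]\d x
\]
is a continuous martingale with quadratic variation $N^{-1}\int_0^t\d s\int_\R u_s(1-u_s)f^2\,\d x$. Let $\mathcal S$ be the set of continuous functions $\R\to[0,1]$ that equal $1$ near $-\infty$ and $0$ near $+\infty$. For $u_0\in\mathcal S$ the solution exists and is unique in law (Shiga \cite{Shi88}). It remains in $\mathcal S$, and its interface is bounded on bounded time intervals (Mueller and Sowers \cite{MS95}). The position of the front is $X_t=X(u_t)$, where
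\[
X(u):=\int_\R\big[u(x)-\bm 1_{\{x<0\}}\big]\d x .
\]
Our main result determines the growth rates of its cumulants $\cum_n(X_t)$.

\begin{theorem}\label{th:main}
There is $N_0$ such that for all $N\ge N_0$, $n\ge1$ and $u_0\in\mathcal S$, the limit
\[
c_n(N):=\lim_{t\to\infty}t^{-1}\cum_n(X_t)
\]
exists and does not depend on $u_0$. For each $n\ge2$ there is $\delta_n>0$ such that, as $N\to\infty$,
\begin{align}\label{eq:main}
c_n(N)=\frac{2\pi^2\,n!\,\zeta(n)}{\log^3N}\Big(1+O\big((\log N)^{-\delta_n}\big)\Big),
\end{align}
where $\zeta$ is the Riemann zeta function. In particular, as $t\to\infty$, $(X_t-c_1(N)t)/\sqrt t$ converges in distribution to a centred Gaussian variable, whose variance satisfies $c_2(N)\sim 2\pi^4/(3\log^3N)$.
\end{theorem}

Formula \eqref{eq:main} was conjectured by Brunet, Derrida, Mueller and Munier \cite[(6a), (6b)]{BDMM06}, after Brunet and Derrida \cite{BD01} had seen a diffusion constant of order $\log^{-3}N$ in simulations. The closest published result on \eqref{eq:FKPP} concerns the velocity. Mueller, Mytnik and Quastel \cite{MMQ11} proved that it equals $2-\pi^2/\log^2N+O(\log\log N/\log^3N)$, which confirmed the prediction of \cite{BD97}. Fluctuations of fully pushed fronts, a different regime, were recently studied in \cite{EFHP26}. To our knowledge, \eqref{eq:main} had not been proved for \eqref{eq:FKPP} for any $n\ge2$.

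On fluctuations of pulled fronts, the closest work is that of Maillard \cite{Mai16}, which builds on Berestycki, Berestycki and Schweinsberg \cite{BBS13}. He showed that, on the time scale $\log^3N$, the position of a branching Brownian motion with selection converges to a L\'evy process with the predicted cumulants. As he points out, such a theorem does not describe longer times. In \eqref{eq:main} the limit $t\to\infty$ comes first, so a rare but long-lived state of the front could dominate $c_n(N)$ and still be invisible in the scaling limit. The next theorem excludes such states. Put
\[
R(u):=\log\int_\R\e^xu(x)\,\d x,\qquad H(u):=R(u)-X(u)\ge0,
\]
and let $P_t(u_0\,,\cdot)$ be the law of the \emph{shape} $u_t(X_t+\cdot)$.

\begin{theorem}\label{th:mix}
There are $c,C,N_0>0$ such that for $N\ge N_0$ the shape has a unique invariant law $\pi_N$, $\int\e^{H/(2\log^3N)}\d\pi_N\le C$, and for all $u_0\in\mathcal S$ and $t\ge0$,
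\[
\|P_t(u_0\,,\cdot)-\pi_N\|_{\TV}\le C\exp\Big\{\frac{H(u_0)}{\log^3N}-\frac{c\,t}{\log^3N\,\log\log N}\Big\}.
\]
\end{theorem}

Our starting point is the method of Li and Pu \cite{LP21}. They obtain the fluctuations of an equation with a square-root coefficient from its Laplace functional, which reduces the problem to a deterministic log-Laplace equation. Ahead of the front, \eqref{eq:FKPP} resembles a super-Brownian motion with log-Laplace equation $\partial_tw=w''+w-w^2/(2N)$. We test $u$ against the translates of a travelling wave of this equation. The noise at the tip then cancels exactly, and the remaining drift comes from the bulk, where $u$ is almost deterministic. A second Laplace functional shows that two nearby fronts coalesce.

Several ingredients come from elsewhere. A weight solving a nonlinear wave equation appears in the tuned model of Hallatschek \cite{Hal11}, and the cancellation is related to the self-duality in \cite{AS05}. The length $\log N+3\log\log N$ and the linear version of our weight come from \cite{BDMM06,BBS13}. Comparison with a Dirichlet heat equation is used in the spirit of \cite{HNRR13}.

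Section \ref{sec:pre} introduces the Laplace functional, and Section \ref{sec:det} contains the deterministic estimates. Sections \ref{sec:eq} and \ref{sec:mix} establish local equilibrium and Theorem \ref{th:mix}. Theorem \ref{th:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

Throughout, $N$ is large and $\langle f\,,g\rangle:=\int_\R fg\,\d x$. The constants $c,C>0$ and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend neither on $N$ nor on the profile under consideration. Total variation distance takes values in $[0,1]$. The \emph{drift} and the \emph{variance rate} of a continuous semimartingale are the time derivatives of its finite variation part and of its quadratic variation. Set
\[
L:=\log N+3\log\log N .
\]
For $r>\pi$ let $\omega_r=\pi/r$, $\lambda_r=\sqrt{1-\omega_r^2}$, $v_r=2\lambda_r$ and $S_r(x)=\sin(\omega_rx)/\omega_r$. Note that $\e^{\lambda_rx}\asymp\e^x$ for $|x|\le r$. The index $r$ is omitted when $r=L$.

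\begin{lemma}\label{lem:wave}
For large $r$ there are $\kappa_r\asymp1$ and a decreasing solution of $\phi_r''+v_r\phi_r'+\phi_r(1-\phi_r)=0$ on $(-\infty,r]$, with $\phi_r(-\infty)=1$ and $\phi_r(r)=0$, such that $h_r(x):=\e^{\lambda_rx}\phi_r(x)$ satisfies
\begin{align}\label{eq:h}
h_r(x)=\kappa_rS_r(x)+\int_x^rS_r(y-x)\phi_r(y)h_r(y)\,\d y,\qquad x\le r.
\end{align}
Moreover, $\phi_r(1-\phi_r)\le3|\phi_r'|$, $c\le\phi_r(0)\le1-c$, $h_r$ increases on $(-\infty,r/5]$, and on $[0,r]$,
\[
h_r(x)\asymp(1+x)\wedge(r-x),\qquad |h_r-\kappa_rS_r|+|h_r'-\kappa_rS_r'|\lesssim\e^{-x/2}.
\]
\end{lemma}

\begin{proof}
We drop the index. Since $v<2$, phase plane analysis \cite{AW78} gives a decreasing solution that starts from $1$ and vanishes at a finite point $x_0$. Normalize it for now by $\phi(0)=1/2$. As $r\to\infty$ it converges locally uniformly to the wave of speed $2$, so $x_0\to\infty$.

The function $p=-\phi'/\phi$ solves $p'=p^2-vp+1-\phi$. Hence $g=p-(1-\phi)/3$ satisfies $g'\ge-7g/3$ and $g(-\infty)=0$, so $g\ge0$. In particular $\phi(x)\le\e^{-x/6}$ on $[0,x_0]$. Since $h''+\omega^2h=\phi h$,
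\begin{align}\label{eq:duh}
h(x)=\int_{-\infty}^xS(x-y)\phi(y)h(y)\,\d y .
\end{align}
Gronwall's lemma gives $h\lesssim1+x$ on $[0,x_0]$, so $\phi h=\e^{-\lambda x}h^2\lesssim\e^{-|x|/2}$. Therefore the integral in \eqref{eq:duh}, taken over $(-\infty,x_0]$, equals $\kappa S(x-b)$ with $\kappa\asymp1$ and $|b|\lesssim1$. Thus
\[
h(x)=\kappa S(x-b)+\int_x^{x_0}S(y-x)\phi(y)h(y)\,\d y .
\]
Taking $x=x_0$ shows that $x_0-b$ is a multiple of $r$. It equals $r$, since otherwise $h(b+3r/2)<0$. Translating by $b$ gives \eqref{eq:h}, with a new $\kappa\asymp1$. The monotonicity of $h$ follows by differentiating \eqref{eq:duh}. The other estimates follow from \eqref{eq:h} and the local convergence.
\end{proof}

Our test function is
\[
w(x):=2N\phi(L-x)\quad(x\ge0),\qquad w(x):=0\quad(x<0).
\]
Put $\alpha:=w'(0+)=2N\kappa\e^{-\lambda L}\asymp L^{-3}$ and $\tilde w:=w-w^2/(2N)$. By Lemma \ref{lem:wave},
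\begin{gather}
w''-vw'+w=\frac{w^2}{2N}+\alpha\delta_0,\qquad \tilde w\le3w',\qquad \tilde w\asymp w\ \text{ on }[0,L],\label{w1}\\
w(x)\asymp L^{-3}\e^x\big(x\wedge(1+L-x)\big)\ \text{ on }[0,L],\qquad w\asymp N\ \text{ on }[L,\infty),\label{w2}\\
w(x)=\alpha\e^{\lambda x}S(x)\big(1+O(\e^{-(L-x)/2})\big)\ \text{ on }(0,L-1].\label{w3}
\end{gather}
It follows from \eqref{w2} that
\begin{align}\label{w4}
w(x-z)\lesssim(1+|z|)\e^{|z|}w(x)\qquad\text{for }x\ge1,\ z\in\R.
\end{align}
For $U\in\mathcal S$ and $z\in\R$, write $U^z=U(z+\cdot)$ and define
\begin{gather*}
Z(z)=\langle U^z,w\rangle,\qquad F(z)=\e^{-Z(z)},\qquad Q(z)=N^{-1}\langle U^z(1-U^z)\,,w^2\rangle,\\
B(z)=\langle(U^z)^2,\tilde w\rangle-\alpha U(z),\qquad B^*(z)=\langle(U^z)^2,\tilde w\rangle+\alpha U(z).
\end{gather*}
Then $F$ is a distribution function, and there is a unique $\xi=\xi(U)$ with $Z(\xi)=1$. By \eqref{w2} and \eqref{w4}, there is a constant $C_0\ge1$ such that
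\begin{align}\label{Zrough}
Z(\xi-1)\le C_0,\qquad X(U)-z-L\le Z(z)\le C_0\,\e^{R(U)-z}.
\end{align}

We evaluate these functionals at $U_t:=u_t(vt+\cdot)$ and write $Z_t$, $\xi_t$, and so on. Since $u$ is continuous and has a compact interface, approximation allows $w$ as a test function. By \eqref{w1}, $Z_t(z)$ has drift $Q/2-B$ and variance rate $Q$. It\^o's formula gives the basic identities
\begin{align}\label{Laplace}
\text{drift of }\e^{-Z}=\e^{-Z}B,\qquad\text{drift of }\e^{-Z/2}=\e^{-Z/2}\big(\tfrac12B-\tfrac18Q\big).
\end{align}
We will integrate such identities in $z$. This is legitimate after localization, because the integrands vanish for large $z$ and decay exponentially as $z\to-\infty$.

We also need some rough bounds. Write $R_t=R(u_t)$, $H_t=H(u_t)$ and $A_t=\int_0^t\langle u_s\,,1-u_s\rangle\d s$. Then $X_t-A_t$ is a local martingale with quadratic variation $A_t/N$. The process $R_t$ has variance rate and drift
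\begin{align}\label{Rdrift}
q_t:=N^{-1}\e^{-2R_t}\langle u_t(1-u_t)\,,\e^{2x}\rangle,\qquad \text{drift of }R_t\le2-q_t/2 .
\end{align}
By the Cauchy--Schwarz inequality,
\begin{align}\label{qbound}
q\ge\Big(8N\int_z^\infty u\,\d x\Big)^{-1}\quad\text{if }u\le\tfrac12\text{ on }[z,\infty)\text{ and }\int_{-\infty}^z\e^xu\,\d x\le\tfrac12\e^R.
\end{align}
Both $\e^{R_t-2t}$ and $\e^{-X_t}$ are supermartingales. Hence, with $\Theta:=\sup_t(R_t-R_0-2t)+\sup_t(X_0-X_t)$,
\begin{align}\label{rough}
\P\{\Theta>y\}\le2\e^{-y/2},\qquad H_t\le H_0+2t+\Theta,\qquad \E A_t\le2t+\E H_0.
\end{align}
The last bound uses $X_t\le R_t$ and Jensen's inequality.

Finally, we separate the noise from the equation. Let $k_t(x)=\e^{-t}(4\pi t)^{-1/2}\e^{-x^2/(4t)}$, and set
\[
\eta_t(x)=\int_0^t\!\!\int_\R k_{t-s}(x-y)\sqrt{u_s(y)(1-u_s(y))/N}\,W(\d s\,\d y),\qquad\sigma=\inf\{t:\|\eta_t\|_\infty>N^{-1/3}\}.
\]

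\begin{lemma}\label{lem:noise}
For all $t$, $\P\{\sigma\le t,\ A_t\le N\}\lesssim1/N$. Hence $\P\{\sigma\le t\}\lesssim(1+t+\E H_0)/N$.
\end{lemma}

\begin{proof}
Stop the integrand when $A$ reaches $2N$. The factorization formula \cite{DKZ87} reads $\eta_t=C\int_0^t(t-s)^{-4/5}k_{t-s}*\tilde\eta_s\,\d s$, where $\tilde\eta$ is defined like $\eta$ with the kernel $t^{-1/5}k_t$. Since $\|k_t\|_{L^{12/11}}\lesssim\e^{-t}t^{-1/24}$, H\"older's inequality gives
\[
\sup_t\|\eta_t\|_\infty^{12}\lesssim\int_0^\infty\|\tilde\eta_s\|_{L^{12}}^{12}\,\d s .
\]
The function $t^{-2/5}k_t(x)^2$ is integrable on $\R_+\times\R$, and $u(1-u)\le1$. By the Burkholder and Jensen inequalities, the right side therefore has expectation at most $CN^{-6}\cdot2N$. Markov's inequality and \eqref{rough} finish the proof.
\end{proof}

The function $V=u-\eta+N^{-1/3}$ is a classical solution of $\partial_tV=V''+u(1-u)+\eta$. So there is an absolute constant $C_1$ such that, for $1\le t<\sigma$,
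\begin{align}\label{V}
u\le V\le u+2N^{-1/3},\qquad|V'|\le C_1,\qquad|\partial_tV-V''-V(1-V)|\le5N^{-1/3}.
\end{align}

\begin{lemma}\label{lem:spread}
For $\varepsilon\in(0,1/2)$ there is $t_\varepsilon$ such that the following holds for large $N$. If $s\ge1$, $s+t_\varepsilon\le t<\sigma$, $u_s(x)\ge\varepsilon$ and $|y-x|\le(2-\varepsilon)(t-s)$, then $u_t(y)\ge1-\varepsilon$.
\end{lemma}

\begin{proof}
We have $V(s\,,\cdot)\ge(\varepsilon-C_1|\cdot-x|)^+$. By \cite{AW78}, the deterministic Fisher--KPP solution started from this function exceeds $1-\varepsilon/2$ within distance $(2-\varepsilon)t$ of $x$, for all $t$ beyond some $t_\varepsilon$. By \eqref{V} and Gronwall's lemma, the claim holds when $t-s\in[t_\varepsilon,2t_\varepsilon]$. Now iterate.
\end{proof}

\section{Deterministic estimates}\label{sec:det}

Put $\ell=L/100$ and $\tau=5\ell^3$. We call $U\in\mathcal S$ \emph{regular} if there is a $C^{1,2}$ function $V:[-\tau,0]\times\R\to[0,2]$ with
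\[
|V(0\,,\cdot)-U|\le2N^{-1/3},\qquad|V'|\le C_1,\qquad|\partial_sV-V''-vV'-V(1-V)|\le5N^{-1/3}.
\]
This property is translation invariant. By \eqref{V}, $U_t$ is regular whenever $\tau+1\le t<\sigma$.

A regular profile is within $2N^{-1/3}$ of a $C_1$-Lipschitz function. Together with \eqref{w2}, this shows that for each fixed $\varepsilon>0$,
\begin{align}\label{small}
Z(z)\le L\quad\Longrightarrow\quad U\le\e^{-c(\varepsilon)L}\ \text{ on }[z+\varepsilon L,\infty).
\end{align}
It also shows that $Z^+(z):=\int_L^\infty U^zw\,\d x$ satisfies
\begin{align}\label{tip}
Z^+\wedge1\lesssim Q .
\end{align}
Indeed, either $U^z\le1/2$ on $[L,\infty)$ and $Z^+\lesssim Q$, or $U^z$ takes the value $1/2$ there and $Q\gtrsim N$.

The next lemma bounds the bulk of a regular profile in terms of
\[
M(U):=\int_{\ell/2}^{L/4}Uw\,\d x .
\]

\begin{lemma}\label{lem:bulk}
Let $U$ be regular with $M(U)\le C_0$. Then there is $\beta=O(1)$ such that
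\begin{align}\label{slope}
\e^{\lambda x}U(x)=\beta x+O(1+x^3/L^2),\qquad0\le x\le\ell .
\end{align}
If $\beta=\kappa\e^a+O(\rho)$ with $|a|\lesssim1$ and $\rho\ge L^{-1/2}$, then $U(x)=\phi(x-a)(1+O(\rho))$ for $|x|\le\sqrt L/4$.
\end{lemma}

\begin{proof}
The function $G=\e^{\lambda x}V\ge0$ satisfies
\begin{align}\label{G}
|\partial_sG-G''-\omega^2G+VG|\le\e^{-L/13}\qquad\text{for }x\le L/4 .
\end{align}

\emph{Step 1.} Let $g$ be the first Dirichlet eigenfunction of $I=[\ell/2,L/4]$, with maximum $1$. Its eigenvalue is less than $165/L^2$. Put $\mu(s)=1+L^{-2}\int_IGg\,\d x$, so that $\mu(0)\lesssim1$ by \eqref{w2}.

Whenever $\mu(s)\le\e^{\ell/4}$, we have $\int_IVg\,\d x\lesssim L^2\e^{-\ell/4}$, and the Lipschitz bound gives $V\le L^{-2}$ on $I$. Integrate \eqref{G} against $g$. The boundary terms are nonnegative, so $\mu'\ge-200\mu/L^2$ at such times. Since $200\tau/L^2=\ell/10$, a continuity argument backwards in time gives $\mu(s)\lesssim\e^{200|s|/L^2}$ on $[-\tau,0]$. The local $L^1$--$L^\infty$ estimate for subsolutions of the heat equation, on cylinders of radius $\ell/4$, now yields
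\begin{align}\label{Gl}
G(s\,,\ell)\lesssim L\,\e^{200|s|/L^2},\qquad-\tau+\ell^2\le s\le0 .
\end{align}

\emph{Step 2.} Let $|a|\lesssim1$, $\sqrt L\le r\le\ell$, $\bar\phi=\phi(\cdot-a)$ and $\bar h=\e^{\lambda x}\bar\phi$. The difference $D=G-\bar h$ satisfies $|\partial_sD-D''-(\omega^2-V-\bar\phi)D|\le\e^{-L/13}$. On $[-r,r]$ we have $\bar h''+(\omega^2-\bar\phi)\bar h=0$ and $\bar h'\ge0$. Hence, for $\rho_1,\rho_2\ge0$, the function
\[
\Psi=\Big(\rho_1+\rho_2\,\e^{-s/(4r^2)}\cos\frac{x+r}{2r}\Big)\bar h+\e^{-r/2}\cos\frac xr
\]
satisfies $\partial_s\Psi\ge\Psi''+(\omega^2-\bar\phi)\Psi+\e^{-L/13}$. At $x=-r$ we have $|D|\le2\e^{-\lambda r}\le\Psi$. By the maximum principle, $|D|\le\Psi$ on $[s_0,0]\times[-r,r]$ as soon as this holds for $s=s_0$ and for $x=r$.

Apply this with $a=\rho_1=0$, $r=\ell$, $s_0=-\tau+\ell^2$ and a large constant $\rho_2$. The condition at $x=\ell$ follows from \eqref{Gl}. The condition at $s_0$ holds because $|s_0|/(4\ell^2)\ge\ell$ and $\phi\gtrsim\e^{-\ell}$ on $[-\ell,\ell]$. Thus
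\begin{align}\label{Gup}
G(s\,,x)\lesssim1+x\qquad\text{on }[-L^2,0]\times[0,\ell].
\end{align}

\emph{Step 3.} On this rectangle let $G_0$ solve $\partial_sG_0=G_0''+\omega^2G_0$, with $G_0=0$ at $x=0$ and $G_0=G$ on the rest of the parabolic boundary. By \eqref{Gup}, $VG+\e^{-L/13}\lesssim\e^{-x/2}$. The barrier $C\e^{\omega^2(s+L^2)}(2-\e^{-x/2})$ therefore shows that $|G-G_0|\lesssim1$.

The odd extension of $G_0$ solves the same equation and is $O(L)$. With $\beta=G_0'(0\,,0)$, interior derivative estimates give $\beta=O(1)$ and
\begin{align}\label{Gexp}
G(s\,,x)=\beta x+O\big(1+x(|s|+x^2)/L^2\big)
\end{align}
for $-L^2/2\le s\le0$ and $0\le x\le\ell/2$. For $\ell/2\le x\le\ell$ this follows from \eqref{Gup}. This proves \eqref{slope}.

For the last claim, use Step 2 with $r=\sqrt L$ and $s_0=-L^{3/2}$. By \eqref{Gexp} we may take $\rho_1=C\rho$, and by \eqref{Gup} we may take $\rho_2=C\e^{-\sqrt L/4}$.
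\end{proof}

\begin{proposition}\label{prop:drift}
Let $U$ be regular. There are $a\in\R$ with $Z(a)\ge1$ and a function $\varrho\ge0$ with $\int\varrho\,\d z\le\e^{-cL}$ such that, for $\vartheta\in\{1/2,1\}$ and all $z$,
\begin{align}\label{Bfine}
\e^{-\vartheta Z(z)}B^*(z)\lesssim L^{-3}\,\e^{-3|z-a|/4-\vartheta Z(z\vee a)}+\varrho(z).
\end{align}
In particular,
\begin{align}\label{Bint}
\int_\R\e^{-Z/2}B^*\,\d z\lesssim L^{-3}.
\end{align}
\end{proposition}

\begin{proof}
By \eqref{w1}, $B^*\le3|Z'|+\alpha U$. Also $Z(z)\ge c\alpha(\int_z^\infty U\,\d x-1)$, which gives $\alpha\int\e^{-Z/4}U\,\d z\lesssim1$. Hence
\begin{align}\label{Bleft}
\int_{\{Z>L\}}\e^{-Z/2}B^*\,\d z\lesssim\e^{-L/4}.
\end{align}
Suppose that $M(U)\le C_0$ and $Z(0)\le L$. Use \eqref{slope} on $[0,\ell]$, \eqref{small} on $[\ell,\infty)$, and $w(x)\lesssim L^{-3}x^+\e^x$. This gives
\begin{align}\label{Bstar}
B^*(z)\lesssim L^{-3}(1+|z|)\e^{-z}+\big[\e^{-cL}|Z'(z)|+U(z)\bm 1_{\{z>\ell\}}\big].
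\end{align}
The integral of the bracket against $\e^{-Z/2}$ is at most $2\e^{-cL}+L/w(\ell)$, which is exponentially small in $L$.

In general, let $Z(z_0)=L$, and let $a$ be the smallest $z\ge z_0$ with $M(U^z)\le1$. Then $1\le Z(a)\le L$, and \eqref{Bstar} applies to $U^a$. This proves \eqref{Bfine} for $z\ge a$, while \eqref{Bleft} covers $z<z_0$. If $a>z_0$, then $M(U^a)=1$, and \eqref{w2} gives
\[
Z(z)\ge Z(a)-1+c\,\e^{a-z}\qquad\text{for }0\le a-z\le L/4 .
\]
Hence $a-z_0\lesssim\log L$, and \eqref{Bfine} holds on $[z_0,a]$ as well.
\end{proof}

We now describe the profiles that are close to equilibrium. Let $g_k(x)=\sin(k\omega x)/\sin(\omega x)$ on $[0,L]$, extended continuously by constants. This is a Chebyshev polynomial in $\cos\omega x$. So $g_k$ is $C^1$, and on $(0,L)$,
\begin{align}\label{gk}
|g_k|\le k,\qquad|g_k'|\le k^3\omega^2S,\qquad g_k''+2(S'/S)g_k'=-(k^2-1)\omega^2g_k .
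\end{align}
Put $Y_k(z)=\langle U^z,wg_k\rangle$. For an integer $J$, we call $U$ \emph{$J$-balanced} if there is $z\in[\xi-1,\xi]$ with $|Y_k(z)|\le J^{-4}$ for $2\le k\le J+1$.

Let $\nu=\alpha\kappa L^3/(2\pi^2)\asymp1$, and define
\begin{align}\label{Lambda}
\Lambda(b):=2\pi^2b\Big(\log\nu-\frac{\Gamma'(1-b)}{\Gamma(1-b)}\Big).
\end{align}
The series for the digamma function gives $\Lambda^{(n)}(0)=2\pi^2n!\,\zeta(n)$ for $n\ge2$, and $\operatorname{Re}\Lambda(i\theta)\le0$ for real $\theta$.

\begin{proposition}\label{prop:bal}
There are $J_0$ and $\varepsilon_0\in(0,1/100)$ with the following property. Let $J_0\le J\le L^{1/30}$, and let $U$ be regular and $J$-balanced with $\xi=0$. Then:

{\rm(i)} $U=\phi(\cdot-a)(1+O(1/J))$ on $[-\log L,\log L]$ for some $a=O(1)$. Also $U\gtrsim\phi$ on $[0,\varepsilon_0L]$, and $Z(z)\gtrsim\e^{-z}$ on $[-L/4,0]$.

{\rm(ii)} For $|\theta|\le1$,
\begin{align*}
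\int_\R\e^{i\theta z}\,\d F(z)&=\Gamma(1-i\theta)+O(J^{-1/4}),\\
-i\theta L^3\int_\R\e^{i\theta z}F(z)B(z)\,\d z&=\Lambda(i\theta)\Gamma(1-i\theta)+O(J^{-1/4}).
\end{align*}
\end{proposition}

\begin{proof}
Translate so that the point $z$ in the definition of balance is $0$. Then $\xi\in[0,1]$ and $1\le Z(0)\le C_0$. Define $a$ and $\xi'$ by $Z(0)=\nu\e^a=\e^{\xi'}$.

Let $p=((1+\cos\omega x)/2)^J$ on $[0,L]$, extended by constants. Then $p=\sum_{k\le J+1}\gamma_kg_k$, where $|\gamma_k|\le2$ and $\gamma_1=2\pi^2L^{-3}\int_0^LpS^2\,\d x\asymp J^{-3/2}$. Therefore
\begin{align}\label{test}
\langle U\,,wp\rangle=\gamma_1Z(0)+O(J^{-3}).
\end{align}
Since $p\le\e^{-cJx^2/L^2}$ for $x\ge0$, \eqref{w3} and \eqref{slope} show that the left side equals $\gamma_1\nu\beta/\kappa+O(J^{-5/2}+(JL)^{-1})$. Thus $\beta=\kappa\e^a+O(1/J)$. Lemma \ref{lem:bulk} now gives the first two claims of (i). The third follows from the second and \eqref{w2}.

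Formula \eqref{test} also holds with $p(L-\cdot)$ in place of $p$. Hence the complement of $[L/\sqrt J,L-L/\sqrt J]$ contributes $O(J^{-3/2})$ to $\langle U\,,w\rangle$. Let $|z|\le\frac12\log J$. Use \eqref{w3} inside that interval, \eqref{w4} outside it, and $U\le1$ for $x\le1$. We obtain
\begin{align}\label{Zeq}
Z(z)=\e^{\xi'-z}+O(J^{-3/4}),\qquad\text{and hence}\qquad\xi=\xi'+O(J^{-3/4}).
\end{align}
By \eqref{small} and \eqref{slope}, the values of $U$ beyond $\sqrt L/4$ contribute $O(\e^{-c\sqrt L})$ to $B(z)$. In the remaining part we replace $U$ by $\phi(\cdot-a)$ and $\tilde w$ by $\alpha\e^{\lambda x}S$. Up to an error $O(L^{-3}J^{-1/3})$, this turns $B(z)$ into
\[
\alpha\e^{\lambda(a-z)}\Big[\int_{z-a}^LS(y-z+a)\phi(y)h(y)\,\d y-h(z-a)\Big]=\alpha\kappa\,\e^{\lambda(a-z)}S(a-z),
\]
by \eqref{eq:h}. Consequently,
\begin{align}\label{Beq}
L^3B(z)=2\pi^2\e^{\xi'-z}(\xi'-z-\log\nu)+O(J^{-1/3}).
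\end{align}
The range $|z|>\frac12\log J$ contributes $O(J^{-1/4})$ to both expressions in (ii). For the first this follows from \eqref{Zeq}. For the second it follows from \eqref{Bleft}, \eqref{Bstar} and the last claim of (i). Insert \eqref{Zeq} and \eqref{Beq}, and substitute $x=\e^{\xi'-z}$. Since
\[
\int_0^\infty x^{-i\theta}\e^{-x}\,\d x=\Gamma(1-i\theta),\qquad\int_0^\infty x^{-i\theta}\e^{-x}\log x\,\d x=\Gamma'(1-i\theta),
\]
we get (ii) after translating back.
\end{proof}

\section{Local equilibrium}\label{sec:eq}

In this section $u_0$ may be random, and we assume $\E H_0\le L^4$.

\begin{proposition}\label{prop:eq}
For $t\ge L^3$, $J\ge1$ and $y>0$,
\begin{gather}
\E\big|\{s\in[L^3,t\wedge\sigma):\ U_s\text{ is not $J$-balanced}\}\big|\lesssim J^{13}\,t/L,\label{badtime}\\
\P\Big\{\sup_{L^3\le s<t\wedge\sigma}|\xi_s-\xi_{L^3}|\ge y\Big\}\lesssim\frac t{yL^3},\label{osc}
\end{gather}
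where $|\cdot|$ in \eqref{badtime} is Lebesgue measure.
\end{proposition}

\begin{proof}
All drift estimates below refer to times in $[\tau+1,\sigma)$. Let
\[
\Delta=\int_\R(\e^{-Z/2}-\e^{-Z})\,\d z,\qquad\mathcal Q=\int_\R\e^{-Z/2}Q\,\d z .
\]
By \eqref{Laplace} and \eqref{Bint}, the drift of $\Delta$ is at most $CL^{-3}-\mathcal Q/8$. By \eqref{w1}, $Z-Z^+\lesssim|Z'|$. So \eqref{tip} gives $\Delta\le\int\e^{-Z/2}(Z\wedge1)\,\d z\lesssim1+\mathcal Q$, and the drift of $\Delta$ is also at most $C-c\Delta$. Moreover, $\Delta\lesssim H+L$ by \eqref{Zrough}, so $\E\Delta_{\tau+1}\lesssim L^4$. The two drift bounds now give
\begin{align}\label{Qint}
\E[\Delta_{L^3};\sigma>L^3]\lesssim1,\qquad\E\int_{L^3}^{t}\mathcal Q_s\bm 1_{\{s<\sigma\}}\,\d s\lesssim t/L^3 .
\end{align}
The nonnegative process $\int|z-\xi_{L^3}|\,\d F_s(z)$ is $O(\Delta_{L^3})$ at time $L^3$. Its drift is $O(L^{-3})$ by \eqref{Bint}, and it dominates $|\xi_s-\xi_{L^3}|/\e$. Optional stopping proves \eqref{osc}.

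We turn to \eqref{badtime}. By \eqref{w1} and \eqref{gk},
\[
(wg_k)''-v(wg_k)'+wg_k=-(k^2-1)\omega^2wg_k+\frac{w^2g_k}{2N}+\alpha k\delta_0+we_k .
\]
Here $e_k=(k^2-1)\omega^2g_k$ on $(L,\infty)$. For $x\in(0,L)$ and $y=L-x$,
\[
|e_k(x)|=2|g_k'(x)|\,\frac{|h'S-hS'|(y)}{h(y)S(y)} .
\]
Now $|h'S-hS'|(y)=\int_y^L\phi hS\lesssim L\phi(y)h(y)$, because $\phi h=\e^{-\lambda y}h^2$ and $h(y')\lesssim(1+y'-y)h(y)$ for $y'\ge y$. Thus $|e_k|\lesssim k^3w/N$ on $(0,\infty)$. By \eqref{w1} and \eqref{tip},
\[
N^{-1}\langle U^z,w^2\rangle\lesssim Q+B^*+Z^+\lesssim(1+Z)(Q+B^*).
\]
Therefore $Y_k$ has drift $-(k^2-1)\omega^2Y_k+O(k^3(1+Z)(Q+B^*))$. Its variance rate is at most $k^2Q$, and $|Y_k|\le kZ$. By It\^o's formula, for $k\ge2$,
\[
\text{drift of }\e^{-2Z}Y_k^2\le-6\omega^2\e^{-2Z}Y_k^2+Ck^4\e^{-Z/2}(Q+B^*).
\]
Integrate in $z$ and $s$, and use $\int\e^{-2Z}Y_k^2\,\d z\lesssim k^2\Delta$, \eqref{Bint} and \eqref{Qint}. This gives
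\[
\E\int_{L^3}^{t}\bm 1_{\{s<\sigma\}}\,\d s\int_\R\e^{-2Z}Y_k^2\,\d z\lesssim k^4\,t/L .
\]
If $U$ is not $J$-balanced, then $\sum_{k=2}^{J+1}\int_{\xi-1}^\xi\e^{-2Z}Y_k^2\,\d z\gtrsim J^{-8}$. Summing over $k$ proves \eqref{badtime}.
\end{proof}

Balance is a statement about weak closeness. The coupling in the next section needs closeness in $L^1$.

\begin{lemma}\label{lem:strong}
Fix $K$, and let $t=t_N\in[2L^3,KL^3]$. If $U_t$ is $\lfloor L^{1/30}\rfloor$-balanced with probability tending to one, then
\[
\int_\R\Big|U_t(\xi_t+x)w(x)-\frac2L\sin^2(\omega x)\bm 1_{[0,L]}(x)\Big|\,\d x\to0\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
In the variable $y=x/L$, the $g_k$ are orthonormal for $2\sin^2(\pi y)\,\d y$, and their span is dense in $C[0,1]$. So the image of $U_t(\xi_t+x)w(x)\,\d x$ under $x\mapsto(x/L)\wedge1$ converges weakly in probability to this measure. Here \eqref{w3} accounts for the bounded shift from the point of balance to $\xi_t$. It thus suffices to prove that the rescaled densities are tight in $L^1[\delta,1-\delta]$ for each $\delta>0$.

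Fix $\rho\in(0,1)$ and a large $b$. Put $t'=t-\rho L^2$, and move the origin to $\xi_{t'}$. Stop at $\sigma$ or when $|\xi_s|$ reaches $b$. By \eqref{osc}, this happens before $t$ with probability $O(K/b)+o(1)$. Let $\chi$ be a smooth cutoff on scale $L$, supported in $[\delta L/3,L-\delta L/3]$ and equal to $1$ on $[\delta L/2,L-\delta L/2]$. Put $G_s=\e^{\lambda x}U_s$. Before stopping, on the support of $\chi$ we have $\int G_s\,\d x\lesssim L^2$ and $U_s\le\e^{-cL}$, with constants depending on $\delta$ and $b$. Moreover,
\[
\partial_s(\chi G)=(\chi G)''-2(\chi'G)'+(\chi''+\omega^2\chi-U\chi)G+\chi\,\e^{\lambda x}\sqrt{U(1-U)/N}\,\dot W .
\]
Apply Duhamel's formula on $[t',t]$. The second and third terms contribute $O(\sqrt\rho\,L^2)$ in $L^1$. The stochastic term has expected squared $L^2$ norm $O(L^3\e^{L-\delta L/3}/N)=o(1)$. After rescaling, the heat flow of $\chi G_{t'}$ lies in a compact subset of $L^1$ that depends only on $\rho,\delta,b$. Letting $\rho\to0$ and then $b\to\infty$ gives tightness.
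\end{proof}

The last lemma of this section shows that a balanced front leaves a saturated region behind it.

\begin{lemma}\label{lem:persist}
After increasing $J_0$, there is $C_2\ge1$ such that the following holds. If $L^3\le s\le t<\sigma$ and $U_s$ is $J_0$-balanced, then
\[
U_t\ge\tfrac34\quad\text{on }\big[\xi_s-(t-s),\ \xi_s-C_2-C_2(t-s)/L^2\big].
\]
If also $t-s\ge C_2(H_s+L)$, the left endpoint can be replaced by $-\infty$.
\end{lemma}

\begin{proof}
We work with $u$ and the function $V$ of \eqref{V}, with the origin at $vs+\xi_s$. Let $r=\varepsilon_0L$ and
\[
\underline V(t\,,x)=\tfrac45\phi_r\big(x+C-(v_r-L^{-2})(t-s)\big),
\]
where $\phi_r$ is extended by zero. Where $\underline V>0$, Lemma \ref{lem:wave} gives
\[
\underline V''+\underline V(1-\underline V)-\partial_t\underline V=\tfrac45\big(L^{-2}|\phi_r'|+\tfrac15\phi_r^2\big)>5N^{-1/3}.
\]
For large $C$ and $J_0$, Proposition \ref{prop:bal}(i) gives $u_s\ge\underline V(s\,,\cdot)$ on $[-\log L,\infty)$ and $u_s\ge9/10$ on $[-\log L,-C]$.

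At $x_*=-\frac12\log L$ we have $V(t\,,x_*)\ge4/5$ for all $t\in[s,\sigma)$. For bounded $t-s$ this follows from $\partial_tV\ge V''-N^{-1/3}$, and afterwards from Lemma \ref{lem:spread}. The maximum principle gives $V\ge\underline V$ on $[x_*,\infty)$. Since $v-v_r\lesssim L^{-2}$, the first claim follows.

By \eqref{Zrough}, $R_s\ge-C$ in these coordinates. Since $\int_{-\infty}^{R}(1-u)\,\d x\le H+1$, every $x\le0$ is within $2H_s+C$ of a point where $u_s\ge1/2$. Lemma \ref{lem:spread} gives the second claim.
\end{proof}

\section{Mixing}\label{sec:mix}

Given $u_0\le\bar u_0$ in $\mathcal S$, there is a pair of solutions $u\le\bar u$ of \eqref{eq:FKPP} whose martingale measures have covariation density $u(1-\bar u)/N$. This is the three-type stepping stone model with frequencies $u$, $\bar u-u$ and $1-\bar u$. Its coefficients are bounded and continuous and preserve the simplex, so the usual lattice approximation (see \cite{Shi88}) constructs it. In the moving frame, $D=\bar U-U\ge0$ solves
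\begin{align}\label{D}
\partial_tD=D''+vD'+(1-2U-D)D+\sqrt{D(1-D)/N}\,\dot W_1
\end{align}
for a white noise $\dot W_1$.

Fix a large constant $y_0$. Put $y_j=2^jy_0$, and let $m$ be the first index with $y_m\ge L/10$. Define the event
\[
\mathcal B=\big\{U_t\ge\tfrac34\text{ on }(-\infty,-y_j]\ \text{ for all }0\le j\le m\text{ and }t\in[jL^3,(j+1)L^3]\big\}.
\]

\begin{lemma}\label{lem:extinct}
If $H(u_0),H(\bar u_0)\le L^4$, then
\[
\P\{D_{(m+2)L^3}\not\equiv0\}\le\P(\mathcal B^c)+C(y_0)\langle D_0\,,w+L^{-3}\rangle+o(1).
\]
\end{lemma}

\begin{proof}
Let $0\le\varphi_t\le1$. By \eqref{D} and It\^o's formula, $\exp\{-2N\langle D_t\,,\varphi_t\rangle\}$ is a submartingale as long as
\begin{align}\label{super}
\partial_t\varphi+\varphi''-v\varphi'+(1-2U)\varphi-\varphi^2\le0
\end{align}
in the sense of distributions. Indeed, the only other term in the drift is a positive multiple of $\langle D^2,\varphi(1-\varphi)\rangle$.

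Let $b_j=L-2y_j$ and $r_j=L-y_j+4$, and define
\[
\psi_j(x)=\e^{\lambda(x-b_j)}S_{r_j}(x+y_j+2),\qquad-y_j\le x\le b_j .
\]
On this interval $\psi_j''-v\psi_j'+\psi_j=(\omega^2-\omega_{r_j}^2)\psi_j\le-15y_jL^{-3}\psi_j$. Also $\psi_j(b_j)>1$, and $0<\psi_j'/\psi_j\le3/2$ at $-y_j$. Extend $\psi_j$ to the left as the $C^1$ solution of $\psi_j''=v\psi_j'$. The extension lies between $\psi_j(-y_j)/5$ and $\psi_j(-y_j)$. Thus
\begin{align}\label{psi}
\psi_j(x)\asymp\e^{x\vee(-y_j)-b_j}\big(1+(x+y_j)^+\wedge(b_j-x)\big),\qquad x\le b_j .
\end{align}
For $t\in[jL^3,(j+1)L^3)$ let
\[
\varphi_t(x)=1\wedge\big(\e^{15y_j(t/L^3-j)}\psi_j(x)\big)\quad(x\le b_j),\qquad\varphi_t(x)=1\quad(x>b_j).
\]
Until the condition in $\mathcal B$ fails, $1-2U\le-1/2$ on $(-\infty,-y_j]$. So $\varphi$ is locally a minimum of supersolutions, and it satisfies \eqref{super}.

By \eqref{psi}, $\psi_{j+1}\lesssim y_j\e^{2y_j}\psi_j$ on $(-\infty,b_{j+1}]$ and $\psi_j\gtrsim\e^{-2y_j}$ on $[b_{j+1},b_j]$. Hence, for large $y_0$, $\varphi$ can only jump downwards at the times $jL^3$. Since $15y_m\ge3L/2$, we have $\varphi_t\equiv1$ just before $T=(m+1)L^3$. Finally, $2N\varphi_0\le C(y_0)(w+L^{-3})$ by \eqref{w2}. With $\mu_t=N\langle D_t\,,1\rangle$, optional stopping gives
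\begin{align}\label{mass}
\E[1-\e^{-2\mu_T};\mathcal B]\le C(y_0)\langle D_0\,,w+L^{-3}\rangle .
\end{align}

After time $T$, stop when $\mu\ge L$, or at the time $\sigma$ of either solution. Until then $D\le1/2$ by \eqref{V}. So $\mu$ has drift at most $\mu$ and variance rate at least $\mu/2$. The function $f(t)=4/(1-\e^{t-T-1})$ solves $f'+f=f^2/4$, and hence $\e^{-f(t)\mu_t}$ is a submartingale on $[T,T+1)$. Since $f(T)<8$ and $f(t)\to\infty$ as $t\to T+1$, Lemma \ref{lem:noise} gives
\[
\P\{\mu_{T+1}>0;\mathcal B\}\le4\,\E[1-\e^{-2\mu_T};\mathcal B]+o(1).
\]
Zero is absorbing for $\mu$, because $\e^{-t}\mu_t$ is a nonnegative supermartingale. Together with \eqref{mass}, this proves the lemma.
\end{proof}

From now on, $T_*:=\lceil2\log L\rceil L^3$.

\begin{proposition}\label{prop:small}
Fix $K$. For large $N$, if $H(u_0),H(u_0')\le KL^3$, then
\[
\|P_{T_*}(u_0\,,\cdot)-P_{T_*}(u_0'\,,\cdot)\|_{\TV}\le1/2 .
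\]
\end{proposition}

\begin{proof}
Run the two solutions independently; a prime refers to the second one. Let $K_1=2+C_2(K+6)$. By \eqref{rough} and \eqref{badtime}, there is a deterministic $t_0\in[K_1L^3,(K_1+1)L^3]$ at which, with probability $1-o(1)$, both profiles are $\lfloor L^{1/30}\rfloor$-balanced and satisfy $\langle u\,,1-u\rangle\le L$. Translate each solution so that $\xi_{t_0}=0$.

We first bound the probability of $\mathcal B$, with time counted from $t_0$. By Proposition \ref{prop:eq}, Lemma \ref{lem:noise} and \eqref{rough}, the following hold outside an event of probability $C\sum_j(K_1+j)/y_j+o(1)\le C_K/y_0+o(1)$:
\begin{itemize}
\item $\sigma>T_*$ and $\Theta\le L$;
\item for each $j\le m$, the oscillation of $\xi$ on $[L^3,t_0+(j+1)L^3]$ is at most $y_j/2$;
\item for each $j\le m$, the times in this interval at which $U$ is not $J_0$-balanced have measure less than $y_jL^2/(4C_2)$.
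\end{itemize}
Assume these, and let $t-t_0\in[jL^3,(j+1)L^3]$. There is a balanced time $s$ with $L^2\le t-s\le L^2+y_jL^2/(4C_2)$. If $y_0\ge8C_2$, Lemma \ref{lem:persist} gives $U_t\ge3/4$ on $[-L^2/2,-y_j]$. There is also a balanced time in $[L^3,2L^3]$. By the choice of $K_1$, the second part of that lemma applies to it and gives $U_t\ge3/4$ on $(-\infty,-L^{3/2}]$. So $\mathcal B$ holds. The same argument applies to $U'$.

On these events $\langle|U_{t_0}-U_{t_0}'|\,,1\rangle\lesssim L$. By Lemma \ref{lem:strong}, $\langle|U_{t_0}-U_{t_0}'|\,,w\rangle\to0$ in probability. Let $\bar U=U_{t_0}\vee U_{t_0}'$, and note that $H(\bar U)\le H_{t_0}\vee H_{t_0}'+\log2$. Condition on both solutions up to time $t_0$, and apply Lemma \ref{lem:extinct} to each of the pairs $(U_{t_0},\bar U)$ and $(U_{t_0}',\bar U)$. Since $t_0+(m+2)L^3\le T_*$, the Markov property and the triangle inequality bound the distance by $C_K'/y_0+o(1)$. Now choose $y_0$ large.
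\end{proof}

It remains to show that wide fronts contract. Mass far ahead of the bulk either dies, which lowers $R$, or creates an additional interface, which makes $X$ advance faster than $R$.

\begin{proposition}\label{prop:lyap}
Let $T=L^3$. There are $\gamma<1$ and $C$ such that $\E\,\e^{H_T/T}\le\gamma\,\e^{H_0/T}+C$ for all $u_0\in\mathcal S$.
\end{proposition}

\begin{proof}
By \eqref{rough}, it suffices to show that $H_T\le H_0-cT$ with probability $1-o(1)$, uniformly over $H_0\ge30T$. Assume $X_0=0$, and put $z=R_0-10T\ge20T$. Let $\chi(x)$ equal $0$ for $x\le z$, $\sin((x-z)/2)$ on $[z,z+\pi]$, and $1$ for $x\ge z+\pi$. Then $\chi''\ge-\chi/4$. Put $\mu_t=N\langle u_t\,,\chi\rangle$ and $I_t=\int_1^t\mu_s\,\d s$. The variance rate of $\mu$ is at most $\mu$.

A continuous local martingale $\mathcal M$ started at $0$ stays below $a[\mathcal M]+L$ with probability at least $1-\e^{-2aL}$. So with probability $1-o(1)$, for all $t$:
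\begin{itemize}
\item[(a)] $|X_t-A_t|\le A_t/N+L$;
\item[(b)] $R_t\le R_s+2(t-s)-\frac14\int_s^tq+L$ for $t\ge s$, both when $s=0$ and when $s$ is the first time at which $R\le z+5$;
\item[(c)] the increment of the martingale part of $\mu$ over $[1,t]$ is at least $-I_t/4-L$.
\end{itemize}
By Lemma \ref{lem:noise}, we may also assume that $\sigma>T$ or $A_T>N$.

By \eqref{V}, there is $c_0\in(0,1)$ such that for $1\le t<\sigma$ and every $y$,
\begin{align}\label{c0}
\int_{-\infty}^y(1-u_t)\,\d x\ge1\quad\Longrightarrow\quad\int_{-\infty}^yu_t(1-u_t)\,\d x\ge c_0 .
\end{align}
Indeed, on $(-\infty,y]$ the function $u_t$ either stays above $1/2$ or takes the value $1/2$. If $A_T\ge(2+c_0/2)T$, we are done by (a) and (b). Assume the contrary. Then $\sigma>T$, and $X_t\le3T$ for $t\le T$.

\textbf{Case 1}: $u_s(x)\ge1/4$ for some $s\in[1,L^{5/2}]$ and $x\ge z$. Fix a small $\varepsilon$, and let $r\ge z$ be the rightmost point where $u_s\ge\varepsilon$. By Lemma \ref{lem:spread}, $u_T-u_s\ge-\varepsilon$ everywhere, and $u_T-u_s\ge1-2\varepsilon$ on $[r,r+(2-2\varepsilon)T]$. Test the equation for $V$ against a smooth cutoff on scale $T$, equal to $1$ on $[r,r+2T]$ and supported in $[r-T,r+3T]$. This gives
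\[
\int_s^T\!\!\int_{z-T}^\infty u(1-u)\,\d x\,\d t\ge(2-C\varepsilon)T .
\]
Since $\int_{-\infty}^{z-T}(1-u_t)\,\d x\ge z-T-X_t\ge1$, \eqref{c0} adds $c_0(T-1)$ to $A_T$. For small $\varepsilon$ this contradicts our assumption on $A_T$.

\textbf{Case 2}: $u\le1/4$ on $[1,L^{5/2}]\times[z,\infty)$. During this time the drift of $\mu$ is at least $\mu/2$, so (c) gives $I'\ge I/4-L$. By (b), $\mu_t\le N((R_t-z)^++1)\le13NT$. Hence $I_{t_1}\le8L$ at $t_1=L^{5/2}/2$, since otherwise $I$ would grow at rate $1/8$ and violate this bound.

If $R$ reaches $z+5$ before $t_1$, then (b) gives $R_T\le R_0-7T$. Otherwise \eqref{qbound} gives $q\ge1/(8\mu)$ on $[1,t_1]$. Then $\int_1^{t_1}q\,\d t\ge(t_1-1)^2/(8I_{t_1})\gtrsim L^4$, and (b) again gives $R_T\le R_0-7T$. Since $X_T\ge-L$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mix}]
We use Harris' theorem in the following form \cite{HM11,HMS11}. Suppose that a Markov kernel $P$ and a function $\mathcal V\ge1$ satisfy $P\mathcal V\le\gamma\mathcal V+C$ with $\gamma<1$. Suppose also that $\|P(x\,,\cdot)-P(y\,,\cdot)\|_{\TV}\le1/2$ whenever $\mathcal V(x),\mathcal V(y)\le4C/(1-\gamma)$. Then $P$ has a unique invariant law $\pi$, $\pi(\mathcal V)\le C/(1-\gamma)$, and
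\[
\|P^k(x\,,\cdot)-\pi\|_{\TV}\le C'\mathcal V(x)\e^{-c'k},
\]
where $c',C'>0$ depend only on $\gamma$ and $C$.

Take $P=P_{T_*}$ and $\mathcal V=\e^{H/L^3}$. Iterating Proposition \ref{prop:lyap} gives the first hypothesis, with constants independent of $N$. Proposition \ref{prop:small} gives the second. By uniqueness, $\pi_N$ is invariant under every $P_t$. Since $L\sim\log N$ and $L\ge\log N$, the theorem follows.
\end{proof}

\begin{remark}
The factor $\log\log N$ is the number of doubling steps in Lemma \ref{lem:extinct}, and we do not claim that it is optimal. It does no harm below, because the error in Proposition \ref{prop:bal}(ii) is a negative power of $L$.
\end{remark}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

In the next two lemmas $u_0$ has law $\pi_N$, and $J=\lfloor L^{1/30}\rfloor$. By stationarity, \eqref{badtime} and Lemma \ref{lem:noise}, for every $t$,
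\begin{align}\label{stat}
\P\{U_t\text{ is not $J$-balanced}\}\lesssim L^{-1/2},\qquad\P\{\sigma\le2L^4\}\lesssim L^4/N .
\end{align}
We put $t_1=L^3$ and move the origin to $\xi_{t_1}$.

\begin{lemma}\label{lem:char}
For $L^3\le T\le L^4$ and $|\theta|\le1$,
\[
\big|\E\,\e^{i\theta(\xi_T-\xi_0)}-\e^{\Lambda(i\theta)T/L^3}\big|\lesssim L^{-1/120}\,T/L^3 .
\]
\end{lemma}

\begin{proof}
Consider the bounded process
\[
\Phi_t=\int_\R\e^{i\theta z}\,\d F_t(z)=1+i\theta\int_\R\e^{i\theta z}\big(\bm 1_{\{z>0\}}-F_t(z)\big)\d z,\qquad t\ge t_1 .
\]
By \eqref{Laplace} its drift is $-i\theta\int\e^{i\theta z}FB\,\d z$, which is $O(L^{-3})$ before $\sigma$. Let $f(t)=\E[\Phi_{t\wedge\sigma};\sigma>t_1]$. Proposition \ref{prop:bal}(ii) and \eqref{stat} give, for $t_1\le t\le2L^4$,
\[
f(t)=\Gamma(1-i\theta)\,\E\,\e^{i\theta\xi_t}+O(L^{-1/120}),\qquad L^3f'(t)=\Lambda(i\theta)f(t)+O(L^{-1/120})\ \text{ a.e.}
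\]
Solve this differential equation, using $\operatorname{Re}\Lambda(i\theta)\le0$ and $|\Gamma(1-i\theta)|\gtrsim1$. The claim follows because $\xi$ has stationary increments.
\end{proof}

\begin{lemma}\label{lem:mom}
For every $p\ge1$, $\|\xi_{T_*}-\xi_0\|_{L^p(\P)}\le C_p\log^4L$.
\end{lemma}

\begin{proof}
We have $\int\phi(1-\phi)\,\d x\ge v$. So Proposition \ref{prop:bal}(i) and \eqref{stat} give $\E A_1\ge2-o(1)$. By stationarity, $\E[R_1-R_0]=\E[X_1-X_0]=\E A_1$. Hence \eqref{Rdrift} implies $\E q_{t_1}=o(1)$.

A regular profile with $\xi=0$ satisfies $U\le1/2$ on $[L,\infty)$, $N\int_L^\infty U\,\d x\lesssim1$ and $\int_{-\infty}^L\e^xU\,\d x\lesssim L^3$. By \eqref{qbound}, $R(U)>4\log L$ then forces $q\gtrsim1$. Therefore the event
\[
\mathcal E=\{\sigma>t_1,\ U_{t_1}\text{ is $J$-balanced},\ R(U_{t_1})\le4\log L\}
\]
has probability at least $1/2$.

Let $g(z)=\exp\{(|z|\wedge\sqrt L)/2\}$ and $\mathcal W_t=\int g\,\d F_t$. Then $\mathcal W_t\ge g(\xi_t)/\e$. On $\mathcal E$, \eqref{Zrough} and Proposition \ref{prop:bal}(i) give $\mathcal W_{t_1}\lesssim L^4$. For $a$ as in Proposition \ref{prop:drift}, we claim that
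\[
g(z)F(z\vee a)\le2\,\e^{|z-a|/2}\,\mathcal W\qquad\text{for all }z .
\]
If $a\ge0$, use $\mathcal W\ge g(a)(1-F(a))\ge g(a)/2$. If $z\vee a\le0$, use $\mathcal W\ge g(z\vee a)F(z\vee a)$. If $a<0<z$, use $\mathcal W\ge1$. This proves the claim. By \eqref{Bfine}, the drift $-\int g'FB\,\d z$ of $\mathcal W$ is thus at most $CL^{-3}\mathcal W$ before $\sigma$.

Let $t_2=t_1+\lceil\log^2L\rceil T_*$. The maximal inequality for supermartingales and \eqref{stat} give
\[
\P\Big\{\sup_{t_1\le t\le t_2+T_*}|\xi_t|\ge\log^4L\ \Big|\ \mathcal E\Big\}\lesssim L^4\e^{C\log^3L-(\log^4L)/2}+L^4/N .
\]
We have $\E[\e^{H_{t_1}/L^3}\mid\mathcal E]\lesssim1$. So by the bound from Harris' theorem, the conditional law of the shape at time $t_2$ is within $C\e^{-c\log^2L}$ of $\pi_N$. It follows that
\[
\P\{|\xi_{T_*}-\xi_0|\ge2\log^4L\}\lesssim\e^{-c\log^2L}.
\]
On the other hand, \eqref{Zrough} and \eqref{rough} give
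\begin{align}\label{crude}
|\xi_t-\xi_0|\lesssim t+L+H_0+\Theta ,
\end{align}
so that $\|\xi_{T_*}-\xi_0\|_{L^{2p}(\P)}\le C_pL^4$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Xi_j=\xi_{jT_*}-\xi_{(j-1)T_*}$. The increments and shapes after a given time depend on the past only through the shape at that time. By the proof of Theorem \ref{th:mix}, the strong mixing coefficients of $(\Xi_j)$ under $\pi_N$ are at most $C\e^{-ck}$ at lag $k$.

A joint cumulant vanishes if its arguments split into two independent groups. Split $j_1\le\dots\le j_n$ at the largest gap, and apply Davydov's covariance inequality \cite{Dav68} to each moment in the cumulant. With Lemma \ref{lem:mom}, this gives
\begin{align}\label{cum}
|\cum(\Xi_{j_1},\dots,\Xi_{j_n})|\le C_n(\log L)^{4n}\,\e^{-c(j_n-j_1)/n}.
\end{align}
Sum over the indices and use stationarity. There are numbers $\bar c_n=\bar c_n(N)$ such that, under $\pi_N$,
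\begin{align}\label{linear}
\big|\cum_n(\xi_{kT_*}-\xi_0)-\bar c_n\,kT_*\big|\le C_n(\log L)^{4n}\qquad\text{for all }k\ge1 .
\end{align}

Now fix $N$ and $u_0\in\mathcal S$. By Proposition \ref{prop:lyap} and \eqref{rough}, $\sup_t\E\,\e^{H_t/L^3}<\infty$. By \eqref{crude}, the $\Xi_j$ have bounded moments of every order. So \eqref{cum} still holds, with a constant that depends on $N$ and $u_0$. By Theorem \ref{th:mix}, the joint cumulants approach their stationary values exponentially fast as $j_1\to\infty$. With $k=\lfloor t/T_*\rfloor$, write
\[
X_t=vt+\xi_0+\sum_{j\le k}\Xi_j+\Xi',\qquad\Xi'=X_t-vt-\xi_{kT_*}.
\]
The variable $\Xi'$ has bounded moments and obeys the same mixing bound as $\Xi_{k+1}$. Hence $\cum_n(X_t)=c_n(N)t+O_{N,n,u_0}(1)$, where $c_1=v+\bar c_1$ and $c_n=\bar c_n$ for $n\ge2$. This proves that the limits exist. The central limit theorem follows by the method of moments.

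It remains to evaluate $\bar c_n$ for $n\ge2$. Let $T=\lceil L^\delta\rceil T_*$, where $\delta>0$ is small, and put
\[
f(\theta)=\E_{\pi_N}\e^{i\theta(\xi_T-\xi_0)}-\e^{\Lambda(i\theta)T/L^3},\qquad|\theta|\le1 .
\]
By Lemma \ref{lem:char}, $|f|\lesssim L^{2\delta-1/120}$. By Lemma \ref{lem:mom}, the $j$-th derivative of each of the two terms is at most $C_jL^{2j\delta}$. For $j\le n$ we use the interpolation inequality
\[
|f^{(j)}(0)|\le C_n\Big(\|f\|_\infty+\|f\|_\infty^{1-j/(n+1)}\|f^{(n+1)}\|_\infty^{j/(n+1)}\Big).
\]
If $\delta$ is small enough in terms of $n$, it gives $|f^{(j)}(0)|\le C_nL^{-1/(200(n+1))}$. A cumulant is a fixed polynomial in the moments. So, after decreasing $\delta$ again,
\[
\cum_n(\xi_T-\xi_0)=\Lambda^{(n)}(0)\,T/L^3+o(1).
\]
Comparison with \eqref{linear} yields
\[
L^3c_n(N)=\Lambda^{(n)}(0)+O\big(L^{-\delta}(\log L)^{4n}\big).
\]
Since $\Lambda^{(n)}(0)=2\pi^2n!\,\zeta(n)$ and $L=\log N+3\log\log N$, this proves \eqref{eq:main} with $\delta_n=\delta/2$.
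\end{proof}

\end{document}
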